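\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\begin{document}

\title{On the growth of the discrepancy\\ of balls with a prescribed radius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The classical lower bounds for the discrepancy of discs use at least two radii. We prove that any one radius already forces polynomial growth. For every locally finite set $P$ in the plane and every $r\geq 1$,
\begin{equation*}
\sup_{x}\left| \#\left( P\cap B(x,r)\right) -\pi r^{2}\right| \geq cr^{1/3},
\end{equation*}
with $c>0$ an absolute constant. In particular the left hand side, whose growth Erd\H{o}s asked about in 1964, tends to infinity. On the two dimensional torus, $N$ points have $L^{2}$ discrepancy at least $cN^{1/6}$ with respect to the translates of any fixed disc. We prove analogous bounds for smooth convex bodies in every dimension $d\geq 2$, and on spheres, where the hemisphere is the only cap whose discrepancy can stay bounded.
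\end{abstract}

\section{Introduction}

A theorem of Montgomery \cite[Chapter 6]{Mon} says that $N$ points in the torus $\mathbb{T}^{2}$ are never evenly distributed with respect to discs of two sizes:
\begin{equation*}
\int_{\mathbb{T}^{2}}\left( \left| D(x,1/4)\right| ^{2}+\left| D(x,1/2)\right| ^{2}\right) dx\geq cN^{1/2}.
\end{equation*}
Here $D(x,r)$ is the discrepancy of the disc with center $x$ and radius $r$,
\begin{equation*}
D(x,r)=\sum_{j=1}^{N}\chi _{B(x,r)}(x_{j})-N\pi r^{2}.
\end{equation*}

The proof needs two radii because the Fourier transform of a disc has zeros, and one disc does not detect the frequencies near them. The theorems of Schmidt \cite{Sch} and Beck \cite{Be87} use a whole range of radii. The same difficulty appears in a question of Erd\H{o}s \cite{Er}. For an infinite set $P$ in the plane, let
\begin{equation*}
f(r)=\sup_{x}\left| \#\left( P\cap B(x,r)\right) -\pi r^{2}\right| ,\qquad F(r)=\sup_{s\leq r}f(s).
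\end{equation*}
Erd\H{o}s asked how fast these quantities grow. Beck's theorem gives $F(r)\geq cr^{1/2}$, but it does not exclude that $f$ is bounded along a sequence of radii tending to infinity.

The one radius problem has two parts: whether the discrepancy tends to infinity, and what its exact order is. To our knowledge even the first part has remained open for arbitrary point sets, in the plane and in the torus. See \cite{BMS} and \cite{BGGM} for recent accounts. There are lower bounds for lattices \cite{PS}, and for discs of fixed radius cut by the boundary of a square \cite{Be88}. For stationary point processes, the variance of the number of points in a ball is large on average over the radius \cite{BB}, and in the plane it is positive for each radius \cite[Lemma 10.1]{FHKR}.

More is known on the $d$ dimensional sphere. If $d\not\equiv 1 \pmod 4$, the mean square discrepancy of caps satisfies the sharp lower bound $cN^{1-1/d}$ for certain radii which are rational multiples of $\pi $ \cite{BMS}, \cite{BGGM}. For almost every radius the known bound is $cN^{1-3/d-\varepsilon }$ \cite{BGG}, and this gives no growth when $d=2$ or $d=3$. In \cite{BMS} it is asked for which radii the discrepancy can be small.

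In this paper we settle the first part of the problem in all these settings. For every $d\geq 2$ and every radius, the hemisphere excepted, the mean square discrepancy is at least $cN^{\gamma }$, where
\begin{equation*}
\gamma =\frac{d-1}{d+1}\ \text{ if }d\not\equiv 1 \pmod 8,\qquad \gamma =\frac{d-3}{d-1}\ \text{ if }d\equiv 1 \pmod 8.
\end{equation*}
This exponent is positive, and it exceeds $1-3/d$ in every dimension. We do not settle the second part. For discs, the best exponent in the mean square lies between $1/3$ and $1/2$.

Our starting point is the work of Brandolini, Colzani, Gigante and Travaglini \cite{BCGT} on the Koksma Hlawka inequality. They recover a measure from its discrepancy by dividing by the Fourier coefficients of a ball. They deal with the small divisors either by choosing a generic radius, which costs derivatives, or by adding a second radius which covers the zeros of the first. Our observation is that for a positive measure no information on the second radius is needed, provided that its Fourier coefficients have the right sign. In the plane the relevant fact is that, for large $\rho $,
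\begin{equation*}
J_{0}(4\rho )\leq -c\rho ^{-1/2}+C\rho ^{1/2}J_{1}(\rho )^{2}.
\end{equation*}
Thus the Fourier transform of the circle of radius $4r$ is negative near the zeros of that of the disc of radius $r$. If too much of the spectrum of the point set were near these zeros, the number of pairs of points at distance about $4r$ would be negative.

Other ingredients have been used before. Konyagin \cite{Kon} exploited the phase of $J_{0}$ along arithmetic progressions, together with positive definiteness, in a problem on distances close to integers. The scale $N^{-2/(d+1)}$ at which we work corresponds to Falconer's threshold for distance sets \cite{Fal}. Our last step is the Cassels Montgomery argument \cite{Mon}. We treat first the torus and Euclidean space, then spheres, and we end with an application to multiple packings.

\section{One radius on a torus}

Throughout the paper $d\geq 2$ and $a=(d-1)/2$. We put $\kappa =1$ if $d\equiv 1 \pmod 8$ and $\kappa =0$ otherwise, so that
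\begin{equation*}
\gamma =1-\frac{1}{a+1-\kappa }.
\end{equation*}
By a smooth convex body we mean a convex body whose boundary is $C^{\infty }$ and has everywhere positive Gaussian curvature. The torus is $\mathbb{T}^{d}=\mathbb{R}^{d}/\mathbb{Z}^{d}$, and points are counted with multiplicity.

\begin{theorem}
\label{main}For every smooth convex body $\Omega $ in $\mathbb{R}^{d}$ there is $c>0$ such that, if $r>0$, if $x_{1},\ldots ,x_{N}$ are points in $\mathbb{T}^{d}$, and if $\lambda =N\left| r\Omega \right| \geq 1$, then
\begin{equation*}
\int_{\mathbb{T}^{d}}\left| \sum_{j=1}^{N}\sum_{n\in \mathbb{Z}^{d}}\chi _{x+r\Omega }(x_{j}+n)-\lambda \right| ^{2}dx\geq c\lambda ^{\gamma }.
\end{equation*}
\end{theorem}

There is no diophantine condition on $r$, and some Fourier coefficients of $r\Omega $ may even vanish. The constant does not depend on $r$, and this will allow us to pass to Euclidean space. The proof consists of four lemmas. The first replaces the division by Fourier coefficients in \cite{BCGT} with a division with remainder. In its applications $w_{n}$ is the power spectrum of a measure, $b_{n}$ is the multiplier of the ball, $q_{n}$ is the multiplier of an auxiliary sphere, and $p_{n}$ is a smoothing factor.

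\begin{lemma}
\label{division}Let $n$ run over a countable set, let $\rho _{n}\geq 0$, $w_{n}\geq 0$, $b_{n}\in \mathbb{C}$, and let
\begin{equation*}
M(Y)=\sum_{\rho _{n}\leq Y}w_{n},\qquad \sum_{\rho _{n}>1}w_{n}\left| b_{n}\right| ^{2}\leq W<+\infty .
\end{equation*}
Let $K\geq 1$ and let $\beta $ be an angle with $\cos \beta \leq 0$. Assume that for all $Y\geq 1$ and $\left| s\right| \leq 1/K$ there are real numbers $p_{n}(Y)$ and $q_{n}(s)$ such that:

(i) $M(Y)\leq KY^{d}(1+W)$;

(ii) $0\leq p_{n}(Y)\leq Ke^{-\rho _{n}/Y}$, and $p_{n}(Y)\geq 1/K$ when $\rho _{n}\leq Y$;

(iii) $\left| q_{n}(s)\right| \leq K$, and when $\rho _{n}>1$,
\begin{equation*}
\left| q_{n}(s)-\rho _{n}^{-a}\cos (\beta +s\rho _{n})\right| \leq K\left( \rho _{n}\left| b_{n}\right| +\rho _{n}^{-a-1}\right) ;
\end{equation*}

(iv) $\sum_{n}w_{n}p_{n}(Y)q_{n}(s)\geq -KY^{\kappa }(1+W)$.

\noindent Then, for every $Y\geq 1$ and with $C$ depending only on $d$ and $K$,
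\begin{equation*}
\sum_{n}w_{n}p_{n}(Y)\leq C\left( Y^{a+\kappa }+Y^{d+1}W\right) .
\end{equation*}
\end{lemma}

\begin{proof}
The assumptions remain true if $W$ is increased, so we may suppose that $W>0$. Define
\begin{equation*}
H(Y)=Y^{\kappa }+Y^{a+2}W,\qquad A=\sup_{Y\geq 1}\frac{M(Y)}{Y^{a}H(Y)}.
\end{equation*}
Since $2a+2=d+1$, the number $A$ is finite by (i). Note that $Y^{\kappa }(1+W)\leq H(Y)$ and $H(2U)\leq (1+2U/Y)^{a+2}H(Y)$. Hence, by (ii), for all $U,Y\geq 1$,
\begin{equation}
\sum_{U<\rho _{n}\leq 2U}w_{n}p_{n}(Y)\rho _{n}^{-a}\leq CAH(2U)e^{-U/Y}\leq CAH(Y)e^{-U/(2Y)}.  \label{block}
\end{equation}
Multiplying by $(2U)^{a}$, summing over $U=1,2,4,\ldots $, and adding the terms with $\rho _{n}\leq 1$, one gets $\sum w_{n}p_{n}(Y)\leq CAY^{a}H(Y)$. It is therefore enough to prove that $A\leq C$.

Let $0<\varepsilon \leq 1/K$, $R=\varepsilon ^{-2}$ and $Y\geq 2R$. The constants $C$ below do not depend on $\varepsilon $. Take $s=\pm \varepsilon /Y$, with the sign chosen so that $s\sin \beta \geq 0$. If $u=\varepsilon \rho /Y$ lies in $[0,1]$, then
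\begin{equation}
\cos (\beta +s\rho )=-\left| \cos \beta \right| \cos u-\left| \sin \beta \right| \sin u\leq -u/2.  \label{sign}
\end{equation}

We estimate the sum in (iv) from above. By (i), the terms with $\rho _{n}\leq R$ contribute at most $CR^{d}H(Y)$. In the other terms we replace $q_{n}(s)$ with $\rho _{n}^{-a}\cos (\beta +s\rho _{n})$, and by (iii) this produces two errors. By (\ref{block}),
\begin{equation*}
\sum_{\rho _{n}>R}w_{n}p_{n}(Y)\rho _{n}^{-a-1}\leq CR^{-1}AH(Y)=C\varepsilon ^{2}AH(Y).
\end{equation*}
By the Cauchy Schwarz inequality and (\ref{block}),
\begin{gather*}
\sum_{\rho _{n}>R}w_{n}p_{n}(Y)\rho _{n}\left| b_{n}\right| \leq W^{1/2}\left\{ K\sum_{\rho _{n}>1}w_{n}p_{n}(Y)\rho _{n}^{2}\right\} ^{1/2} \\
\leq C\left\{ WY^{a+2}AH(Y)\right\} ^{1/2}\leq CA^{1/2}H(Y).
\end{gather*}

It remains to consider
\begin{equation*}
\sum_{\rho _{n}>R}w_{n}p_{n}(Y)\rho _{n}^{-a}\cos (\beta +s\rho _{n}).
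\end{equation*}
By (\ref{block}) with $U=2^{k}Y/\varepsilon $, $k\geq 0$, the terms with $\rho _{n}>Y/\varepsilon $ contribute at most $C\varepsilon ^{2}AH(Y)$. By (\ref{sign}) none of the remaining terms is positive, and by (ii) those with $Y/2<\rho _{n}\leq Y$ contribute at most
\begin{equation*}
-\frac{\varepsilon }{4K}Y^{-a}\left( M(Y)-M(Y/2)\right) .
\end{equation*}

On the other hand, the sum in (iv) is at least $-KH(Y)$. Therefore, for every $Y\geq 2R$,
\begin{equation*}
M(Y)-M(Y/2)\leq C\left( \varepsilon ^{-2d-1}+\varepsilon ^{-1}A^{1/2}+\varepsilon A\right) Y^{a}H(Y).
\end{equation*}
Given any $Y\geq 1$, add these inequalities for those of $Y,Y/2,Y/4,\ldots $ which are at least $2R$, and bound what is left by $M(2R)\leq CR^{d}H(Y)$. Since $a>0$ and $H$ is increasing, the result is
\begin{equation*}
A\leq C\left( \varepsilon ^{-2d-1}+\varepsilon ^{-1}A^{1/2}+\varepsilon A\right) .
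\end{equation*}
Now fix $\varepsilon $ with $C\varepsilon \leq 1/2$. As $A$ is finite, it is bounded in terms of $d$ and $K$.
\end{proof}

\medskip

In the rest of this section constants depend only on $\Omega $. The Fourier transform on $\mathbb{R}^{d}$ is $\widehat{F}(\xi )=\int F(x)e^{-i\xi \cdot x}dx$. Let $h(\xi )=\sup_{x\in \Omega }\xi \cdot x$ be the support function of $\Omega $, and let $\rho (\xi )=\left( h(\xi )+h(-\xi )\right) /2$. This is a norm, and it is $\left| \xi \right| $ for the unit ball. Given $r>0$ and a probability measure $\mu $ on $\mathbb{T}^{d}$, put, for $n\in \mathbb{Z}^{d}$,
\begin{gather*}
\xi _{n}=2\pi rn,\qquad \rho _{n}=\rho (\xi _{n}),\qquad b_{n}=\left| \Omega \right| ^{-1}\widehat{\chi }_{\Omega }(\xi _{n}), \\
w_{n}=\left| \int_{\mathbb{T}^{d}}e^{-2\pi in\cdot x}d\mu (x)\right| ^{2}.
\end{gather*}
The density of $\mu $ in the translates of $r\Omega $, and its variance, are
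\begin{gather*}
u(x)=\left| r\Omega \right| ^{-1}\int_{\mathbb{T}^{d}}\sum_{n\in \mathbb{Z}^{d}}\chi _{x+r\Omega }(y+n)d\mu (y), \\
W=\int_{\mathbb{T}^{d}}\left| u(x)-1\right| ^{2}dx=\sum_{n\neq 0}w_{n}\left| b_{n}\right| ^{2}.
\end{gather*}
For a non negative Borel function $F$ on $\mathbb{R}^{d}$ define
\begin{equation*}
\mathcal{E}(F)=\int_{\mathbb{T}^{d}}\int_{\mathbb{T}^{d}}\sum_{n\in \mathbb{Z}^{d}}r^{-d}F\left( \frac{x-y+n}{r}\right) d\mu (x)d\mu (y).
\end{equation*}
If $F$ is also a Schwartz function, then Poisson summation gives $\mathcal{E}(F)=\sum w_{n}\widehat{F}(\xi _{n})$.

\begin{lemma}
\label{pairs}If $0\leq F(x)\leq (1+\left| x\right| )^{-d-1}$, then $0\leq \mathcal{E}(F)\leq C(1+W)$.
\end{lemma}

\begin{proof}
The function $g(x)=\left| \Omega \right| ^{-2}\left| \Omega \cap (\Omega +x)\right| $ is an even probability density with compact support. For every $z\in \mathbb{R}^{d}$,
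\begin{equation*}
\mathcal{E}\left( g(\cdot -z)\right) =\int_{\mathbb{T}^{d}}u(x)u(x+rz)dx\leq \int_{\mathbb{T}^{d}}u(x)^{2}dx=1+W.
\end{equation*}
If $\psi (x)=(1+\left| x\right| )^{-d-1}$, then $F\leq \psi \leq C\psi \ast g$. Since $\mu $ is positive,
\begin{equation*}
0\leq \mathcal{E}(F)\leq C\int_{\mathbb{R}^{d}}\psi (z)\mathcal{E}\left( g(\cdot -z)\right) dz\leq C(1+W).
\end{equation*}
\end{proof}

We now choose the auxiliary radius. Let $t=4$ if $d\equiv 0$ or $d\equiv 2 \pmod 8$, let $t=2$ otherwise, and put
\begin{equation}
\beta =(t-1)a\pi /2+\kappa \pi .  \label{beta}
\end{equation}
For $d\equiv 0,1,\ldots ,7 \pmod 8$ the values of $4\beta /\pi $ modulo $8$ are $5,4,3,2,3,4,5,6$. Hence $\cos \beta \leq 0$ in every dimension. We shall also use the fact that, for an even integer $m$ and real numbers $\alpha $ and $\eta $,
\begin{equation}
\left| \cos (\alpha +m\eta )-\cos \alpha \right| \leq 2\left| \sin (m\eta /2)\right| \leq \left| m\right| \left| \sin \eta \right| .  \label{even}
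\end{equation}

\begin{lemma}
\label{phase}There is a measure $\sigma $ with smooth positive density on the boundary of $(\Omega -\Omega )/2$ such that the numbers
\begin{equation*}
q_{n}(s)=(-1)^{\kappa }(t+s)^{a}\,\widehat{\sigma }\left( (t+s)\xi _{n}\right) ,\qquad \left| s\right| \leq 1,
\end{equation*}
are real and satisfy (iii) of Lemma \ref{division}, with $\beta $ as in (\ref{beta}) and with $K$ depending only on $\Omega $.
\end{lemma}

\begin{proof}
Let $G$ be the Gaussian curvature of $\partial \Omega $, let $\nu $ be the outward unit normal, and let $z(\xi )$ be the point where $\nu =\xi /\left| \xi \right| $. The stationary phase formula \cite[Theorem 7.7.14]{Hor} states that, for $g$ smooth and $\left| \xi \right| $ bounded away from zero,
\begin{gather*}
\int_{\partial \Omega }g(z)e^{-i\xi \cdot z}dS(z) \\
=\left( \frac{2\pi }{\left| \xi \right| }\right) ^{a}\sum_{\pm }\left( gG^{-1/2}\right) \left( z(\pm \xi )\right) e^{\mp i\left( h(\pm \xi )-a\pi /2\right) }+O\left( \left| \xi \right| ^{-a-1}\right) .
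\end{gather*}

By the divergence theorem, $\widehat{\chi }_{\Omega }(\xi )=i\left| \xi \right| ^{-2}\int_{\partial \Omega }\xi \cdot \nu (z)e^{-i\xi \cdot z}dS(z)$. Apply the formula to the components of $\nu $. With $A_{\pm }=G\left( z(\pm \xi )\right) ^{-1/2}$ and $\alpha _{\pm }=h(\pm \xi )-a\pi /2$,
\begin{gather}
\widehat{\chi }_{\Omega }(\xi )=i(2\pi )^{a}\left| \xi \right| ^{-a-1}\left( A_{+}e^{-i\alpha _{+}}-A_{-}e^{i\alpha _{-}}\right) +O\left( \left| \xi \right| ^{-a-2}\right) ,  \label{body} \\
\left| A_{+}e^{-i\alpha _{+}}-A_{-}e^{i\alpha _{-}}\right| ^{2}=(A_{+}-A_{-})^{2}+4A_{+}A_{-}\sin ^{2}\left( \rho (\xi )-a\pi /2\right) .  \notag
\end{gather}
Consequently, if $\eta _{n}=\rho _{n}-a\pi /2$ and $\rho _{n}>1$,
\begin{equation}
\left| \sin \eta _{n}\right| \leq C\left( \rho _{n}^{a+1}\left| b_{n}\right| +\rho _{n}^{-1}\right) .  \label{zeros}
\end{equation}

The body $(\Omega -\Omega )/2$ is symmetric and has support function $\rho $. It is again a smooth convex body, because support functions and their Hessians add under Minkowski sums. If $G_{0}$ and $\nu _{0}$ are its curvature and normal, let $\sigma $ have density $2^{-1}(2\pi )^{-a}G_{0}^{1/2}\rho (\nu _{0})^{-a}$ with respect to surface measure. This measure is even, and the stationary phase formula gives
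\begin{equation*}
\widehat{\sigma }(\xi )=\rho (\xi )^{-a}\cos \left( \rho (\xi )-a\pi /2\right) +O\left( \rho (\xi )^{-a-1}\right) .
\end{equation*}
Thus the $q_{n}(s)$ are real and bounded, and for $\rho _{n}>1$,
\begin{equation*}
q_{n}(s)=\rho _{n}^{-a}\cos \left( \beta +s\rho _{n}+t\eta _{n}\right) +O\left( \rho _{n}^{-a-1}\right) .
\end{equation*}
Since $t$ is even, (iii) follows from (\ref{even}) and (\ref{zeros}).
\end{proof}

\begin{lemma}
\label{energy}For every probability measure $\mu $ on $\mathbb{T}^{d}$, every $r>0$ and every $Y\geq 1$,
\begin{equation*}
\sum_{n\in \mathbb{Z}^{d}}w_{n}e^{-\left| \xi _{n}\right| ^{2}/Y^{2}}\leq C\left( Y^{a+\kappa }+Y^{d+1}W\right) .
\end{equation*}
\end{lemma}

\begin{proof}
Let $\varphi _{Y}(x)=(4\pi )^{-d/2}Y^{d}e^{-Y^{2}\left| x\right| ^{2}/4}$ and
\begin{equation*}
p_{n}(Y)=\widehat{\varphi }_{Y}(\xi _{n})=e^{-\left| \xi _{n}\right| ^{2}/Y^{2}}.
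\end{equation*}
We check the assumptions of Lemma \ref{division}. Since $\rho $ is a norm, (ii) holds, and (iii) is Lemma \ref{phase}. Since $\varphi _{Y}(x)\leq CY^{d}(1+\left| x\right| )^{-d-1}$, Lemma \ref{pairs} gives
\begin{equation*}
M(Y)\leq C\mathcal{E}(\varphi _{Y})\leq CY^{d}(1+W),
\end{equation*}
which is (i). For (iv), consider the positive Schwartz function
\begin{equation*}
F(x)=\int \varphi _{Y}\left( x-(t+s)z\right) d\sigma (z).
\end{equation*}
Then
\begin{equation*}
\sum_{n}w_{n}p_{n}(Y)q_{n}(s)=(-1)^{\kappa }(t+s)^{a}\mathcal{E}(F).
\end{equation*}
If $\kappa =0$ this is non negative. If $\kappa =1$ we need an upper bound for $\mathcal{E}(F)$. A ball of radius $\delta $ has $\sigma $ measure at most $C\delta ^{d-1}$, so that $F\leq CY$. Moreover $F(x)\leq CY^{d}e^{-Y^{2}\left| x\right| ^{2}/16}$ outside a fixed ball. Hence $F(x)\leq CY(1+\left| x\right| )^{-d-1}$, and $\mathcal{E}(F)\leq CY(1+W)$ by Lemma \ref{pairs}.
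\end{proof}

\medskip

By duality, Lemma \ref{energy} is an inequality of Koksma Hlawka type. If $f$ is a trigonometric polynomial with frequencies $\left| n\right| \leq Y/r$, then
\begin{equation*}
\left| \int_{\mathbb{T}^{d}}f\,d\mu -\int_{\mathbb{T}^{d}}f\,dx\right| \leq C\left( Y^{(d+1)/2}W^{1/2}+Y^{(a+\kappa )/2}\right) \left\| f\right\| _{L^{2}\left( \mathbb{T}^{d}\right) }.
\end{equation*}
The first term is what the division in \cite{BCGT} would give if there were no small divisors. The second term is the price for the zeros. It makes the inequality useless for numerical integration, but it grows too slowly to account for an atomic measure.

\medskip

\begin{proof}[Proof of Theorem \ref{main}]
Take $\mu =N^{-1}\sum_{j}\delta _{x_{j}}$. The integral in the statement is $\lambda ^{2}W$. Keeping only the diagonal terms in $\mathcal{E}(\varphi _{Y})$, one obtains
\begin{equation*}
\sum_{n}w_{n}e^{-\left| \xi _{n}\right| ^{2}/Y^{2}}\geq N^{-1}r^{-d}\varphi _{Y}(0)=cY^{d}/\lambda .
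\end{equation*}
By Lemma \ref{energy} there is $C_{0}\geq 1$ such that, for every $Y\geq 1$,
\begin{equation}
Y^{d}/\lambda \leq C_{0}\left( Y^{a+\kappa }+Y^{d+1}W\right) .  \label{last}
\end{equation}
Since $d-a-\kappa =a+1-\kappa $, the choice $Y=(2C_{0}\lambda )^{1/(a+1-\kappa )}$ makes $C_{0}Y^{a+\kappa }$ equal to half of the left hand side. Hence $\lambda ^{2}W\geq \lambda /(2C_{0}Y)=c\lambda ^{\gamma }$.
\end{proof}

\medskip

The theorem has two consequences in Euclidean space.

\begin{corollary}
\label{space}For every smooth convex body $\Omega $ there is $c>0$ such that the following holds for all $r>0$ and $v\geq 2$.

(1) If $P$ is a locally finite set in $\mathbb{R}^{d}$, then
\begin{equation*}
\operatorname*{ess\,sup}_{x\in \mathbb{R}^{d}}\left| \#\left( P\cap (x+r\Omega )\right) -v\right| \geq cv^{\gamma /2}.
\end{equation*}

(2) If $P$ is a stationary point process and $\#(P\cap r\Omega )$ has mean $v$, then $\#(P\cap r\Omega )$ has variance at least $cv^{\gamma }$.
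\end{corollary}

\begin{proof}
Let $Q=[0,L)^{d}$, with $L$ larger than the diameter of $r\Omega $. Let $\mathcal{N}(x)$ and $\mathcal{N}_{L}(x)$ be the numbers of points in $x+r\Omega $ of the sets $P$ and $(P\cap Q)+L\mathbb{Z}^{d}$ respectively, and let $\lambda $ be the mean value of $\mathcal{N}_{L}$ on $Q$. Then
\begin{equation}
L^{-d}\int_{Q}\left| \mathcal{N}_{L}-v\right| ^{2}dx=(\lambda -v)^{2}+L^{-d}\int_{Q}\left| \mathcal{N}_{L}-\lambda \right| ^{2}dx\geq cv^{\gamma }.  \label{periodic}
\end{equation}
Indeed, if $\lambda \leq v/2$ the first term is at least $v^{2}/4$. Otherwise Theorem \ref{main}, with $r/L$ in place of $r$, applies to the second term.

One has $\mathcal{N}_{L}(x)=\mathcal{N}(x)$ when $x+r\Omega \subseteq Q$, and the proportion of the other $x$ in $Q$ tends to zero as $L\rightarrow +\infty $. For these $x$, the number $\mathcal{N}_{L}(x)$ is bounded by a sum of at most $2^{d}$ terms $\mathcal{N}(x-Lm)$ with $m\in \mathbb{Z}^{d}$. If the supremum in (1) is finite, their contribution to the left hand side of (\ref{periodic}) tends to zero, and (1) follows. If the variance in (2) is finite, the same is true of the expectation of their contribution, since all $\mathcal{N}(x)$ have the same law. Taking expectations in (\ref{periodic}) gives (2).
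\end{proof}

\medskip

For the disc and $v=\pi r^{2}$, part (1) says that the function of Erd\H{o}s satisfies
\begin{equation*}
f(r)\geq cr^{1/3}\qquad \text{for every }r\geq 1.
\end{equation*}
By part (2), every stationary point process in the plane with unit intensity has number variance at least $cr^{2/3}$ in a disc of any radius $r\geq 1$.

We end this section with a comment on the exponent. By (\ref{body}), cubic grids have mean square discrepancy $O(N^{1-1/d})$, so $\gamma $ cannot be replaced by a number larger than $1-1/d$. For balls in dimension $d\equiv 1 \pmod 4$ a logarithmic saving is known \cite{PS}, and in fact a power is lost. Let $r=1/2$, and take the grid with step $1/m$ in the first direction and step $1/l$ in the others, where $m=k^{d}$ and $l=k^{d+2}$. Since $a$ is even, the main term in (\ref{body}) vanishes at the points $\xi _{n}$ on the first axis. Therefore
\begin{equation*}
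W\leq C\sum_{j\neq 0}\left| jm\right| ^{-d-3}+C\sum_{0\neq n\in \mathbb{Z}^{d-1}}\sum_{j\in \mathbb{Z}}\left( \left| jm\right| +l\left| n\right| \right) ^{-d-1}\leq Cm^{-1}l^{-d}.
\end{equation*}
Here $N=ml^{d-1}$, so the mean square discrepancy is $O(N^{1-\delta })$ with $\delta =(d+2)/(d^{2}+2d-2)>1/d$.

\section{One radius on spheres}

Let $\mathcal{S}$ be the unit sphere in $\mathbb{R}^{d+1}$, with normalized measure $dx$, and let $B(x,r)$ be the cap with center $x$ and geodesic radius $r$. The reproducing kernel $Z_{n}(x\cdot y)$ of the spherical harmonics of degree $n$ satisfies $\left| Z_{n}\right| \leq C(1+n)^{d-1}$. Write
\begin{equation*}
P_{n}^{a}(\vartheta )=C_{n}^{a}(\cos \vartheta )/C_{n}^{a}(1)
\end{equation*}
for the normalized Gegenbauer polynomials. Averaging over the boundary of a cap of radius $\vartheta $ multiplies the harmonics of degree $n$ by $P_{n}^{a}(\vartheta )$. One has $\left| P_{n}^{a}\right| \leq 1$ and $P_{n}^{a}(\pi -\vartheta )=(-1)^{n}P_{n}^{a}(\vartheta )$. Moreover, for every positive index $a$ there is $c_{a}>0$ such that
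\begin{equation}
P_{n}^{a}(\vartheta )=c_{a}(n\sin \vartheta )^{-a}\cos \left( (n+a)\vartheta -a\pi /2\right) +O\left( n^{-a-1}\right) ,  \label{darboux}
\end{equation}
uniformly on compact subsets of $0<\vartheta <\pi $. See \cite[Theorem 8.21.8]{Sz}. By Rodrigues' formula, averaging over a cap of radius $r$ has multiplier $b_{0}=1$ and, for $n\geq 1$,
\begin{equation}
b_{n}=\frac{\int_{0}^{r}P_{n}^{a}(\vartheta )\sin ^{d-1}\vartheta \,d\vartheta }{\int_{0}^{r}\sin ^{d-1}\vartheta \,d\vartheta }=\frac{\sin ^{d}r}{d\int_{0}^{r}\sin ^{d-1}\vartheta \,d\vartheta }\,P_{n-1}^{a+1}(r).  \label{cap}
\end{equation}

In this section constants depend on $d$ and $r$. Put $\rho _{0}=0$ and $\rho _{n}=(n+a)r$ for $n\geq 1$. The auxiliary radius $tr$ used on the torus may now exceed $\pi $, and the passage through the antipode changes the phase. The next lemma finds another multiple of $r$ with the right phase.

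\begin{lemma}
\label{spherephase}Let $0<r<\pi /2$. There are $K\geq 1$ and functions $\theta (s)$ and $c(s)$, defined for $\left| s\right| \leq 1/K$ and with values in compact subsets of $(0,\pi )$ and $(0,+\infty )$ respectively, such that the numbers
\begin{equation*}
q_{n}(s)=(-1)^{\kappa }c(s)P_{n}^{a}\left( \theta (s)\right)
\end{equation*}
satisfy (iii) of Lemma \ref{division}, with $\beta $ as in (\ref{beta}).
\end{lemma}

\begin{proof}
Let $\eta _{n}=\rho _{n}-a\pi /2$. By (\ref{cap}), and by (\ref{darboux}) with index $a+1$,
\begin{equation*}
b_{n}=cn^{-a-1}\sin \eta _{n}+O\left( n^{-a-2}\right)
\end{equation*}
with $c>0$. Hence (\ref{zeros}) holds also here.

Since $0<1-2r/\pi <1$, there is a positive integer $j$ with
\begin{equation*}
t/2-1<j\left( 1-2r/\pi \right) <t/2.
\end{equation*}
With $k=j-t/2$, this says that $0<2jr-k\pi <\pi $. So $\vartheta (s)=(2j+s)r-k\pi $ stays in a compact subset of $(0,\pi )$ when $\left| s\right| $ is small. Let $\theta (s)=\vartheta (s)$ if $k$ is even and $\theta (s)=\pi -\vartheta (s)$ if $k$ is odd. Then $P_{n}^{a}(\theta (s))=(-1)^{kn}P_{n}^{a}(\vartheta (s))$, and for $n\geq 1$,
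\begin{equation*}
(n+a)\vartheta (s)-a\pi /2=(t-1)a\pi /2+s\rho _{n}+2j\eta _{n}-kn\pi .
\end{equation*}
Take $c(s)=c_{a}^{-1}\left( r^{-1}\sin \vartheta (s)\right) ^{a}$. By (\ref{darboux}),
\begin{equation*}
q_{n}(s)=\rho _{n}^{-a}\cos \left( \beta +s\rho _{n}+2j\eta _{n}\right) +O\left( \rho _{n}^{-a-1}\right) ,
\end{equation*}
and (iii) follows from (\ref{even}) and (\ref{zeros}).
\end{proof}

\begin{theorem}
\label{sphere}If $d\geq 2$, $0<r<\pi $ and $r\neq \pi /2$, then there is $c>0$ such that for every $N\geq 1$ and all points $x_{1},\ldots ,x_{N}$ in $\mathcal{S}$,
\begin{equation*}
\int_{\mathcal{S}}\left| \sum_{j=1}^{N}\chi _{B(x,r)}(x_{j})-N\left| B(x,r)\right| \right| ^{2}dx\geq cN^{\gamma }.
\end{equation*}
\end{theorem}

\begin{proof}
Passing to complements, we may assume that $r<\pi /2$. Let $\mu =N^{-1}\sum_{j}\delta _{x_{j}}$ and
\begin{equation*}
w_{n}=\int_{\mathcal{S}}\int_{\mathcal{S}}Z_{n}(x\cdot y)d\mu (x)d\mu (y),\qquad W=\sum_{n\geq 1}w_{n}b_{n}^{2}.
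\end{equation*}
The integral in the statement is $N^{2}\left| B(x,r)\right| ^{2}W$. Since $0\leq w_{n}\leq C(1+n)^{d-1}$, assumption (i) of Lemma \ref{division} holds. Assumption (ii) holds for $p_{n}(Y)=z^{n}$ with $z=e^{-r/Y}$, and (iii) is Lemma \ref{spherephase}.

The $p_{n}(Y)$ are the coefficients of the Poisson kernel
\begin{equation*}
\Pi (x,y)=\sum_{n=0}^{+\infty }z^{n}Z_{n}(x\cdot y)=\frac{1-z^{2}}{\left( (1-z)^{2}+z\left| x-y\right| ^{2}\right) ^{(d+1)/2}}.
\end{equation*}
It satisfies $\Pi (x,x)\geq cY^{d}$ and $0\leq \Pi (x,y)\leq CY^{d}\left( 1+Y\left| x-y\right| \right) ^{-d-1}$. Let $F(x,y)$ be the mean value of $\Pi (\cdot ,y)$ on the boundary of $B(x,\theta (s))$. This boundary is a $d-1$ dimensional sphere with radius bounded from below, so that $0\leq F\leq CY$. Moreover
\begin{equation*}
\sum_{n}w_{n}p_{n}(Y)q_{n}(s)=(-1)^{\kappa }c(s)\int_{\mathcal{S}}\int_{\mathcal{S}}F(x,y)d\mu (x)d\mu (y),
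\end{equation*}
and (iv) follows for both values of $\kappa $. By Lemma \ref{division},
\begin{equation*}
cY^{d}/N\leq \int_{\mathcal{S}}\int_{\mathcal{S}}\Pi (x,y)d\mu (x)d\mu (y)=\sum_{n}w_{n}p_{n}(Y)\leq C\left( Y^{a+\kappa }+Y^{d+1}W\right) .
\end{equation*}
This is (\ref{last}) with $N$ in place of $\lambda $, and the same choice of $Y$ gives $N^{2}W\geq cN^{\gamma }$.
\end{proof}

\medskip

The radius $\pi /2$ has to be excluded, because a union of antipodal pairs has discrepancy zero for almost every hemisphere. This answers the question in \cite{BMS} when small means bounded, or of order $N^{o(1)}$: such point sets exist if and only if $r=\pi /2$. Note that Theorem \ref{sphere} also covers the other radii for which some $b_{n}$ vanishes, although caps of these radii do not even detect uniform distribution.

\section{An application}

The number of unit discs with centers in $P$ which cover a point $x$ is the number of points of $P$ in $B(x,1)$. Hence the above results can be read as statements on multiple packings and coverings. Suppose that a family of unit discs covers almost every point of the plane at least $k\geq 2$ times and at most $k^{\prime }$ times. By Corollary \ref{space} with $v=k$,
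\begin{equation*}
k^{\prime }-k\geq ck^{1/6}.
\end{equation*}
Curvature is essential here, since translates of a square can cover almost every point exactly $k$ times.

There is also a weaker one sided consequence. Let $\delta _{k}$ be the supremum of the upper densities of the families of open unit discs which cover no point more than $k$ times. G. Fejes T\'{o}th \cite{FT} proved that
\begin{equation*}
\delta _{k}\leq \frac{\pi }{6}\cot \frac{\pi }{6k}=k-\frac{\pi ^{2}}{108k}+O\left( k^{-3}\right) .
\end{equation*}

Given such a family, with $k\geq 2$, keep the discs contained in a square of side $L$ and repeat them periodically. Only $O(kL)$ discs meet the boundary of the square, and they do not affect the density in the limit. The multiplicity of the periodic family takes values in $[0,k]$. If its mean value is $\lambda $, its variance is therefore at most $\lambda (k-\lambda )$. By Theorem \ref{main}, either $\lambda <1$ or $k-\lambda \geq c\lambda ^{-2/3}$. Letting $L\rightarrow +\infty $ we obtain a bound which is stronger for large $k$:
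\begin{equation*}
\delta _{k}\leq k-ck^{-2/3}.
\end{equation*}

\bigskip

2020 Mathematics Subject Classification. Primary 11K38; Secondary 42B10, 52C15, 60G55.

Key words and phrases. Irregularities of distribution, single radius discrepancy, spherical caps, number variance, multiple packings.

\end{document}
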